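\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\partial}
\let\Re\undefined\DeclareMathOperator{\Re}{Re}
\let\Im\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}

\title[CCM models without a mass restriction]{Continuum Calogero--Moser models\\ without a mass restriction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On both the line and the torus, the focusing continuum Calogero--Moser model is known to be a globally well-posed Hamiltonian system on the ball $\|q\|_{L^2}^2<2\pi$ of the Hardy space $L^2_+$. We remove the mass restriction. Every datum in $L^2_+$ generates a global weak solution, and the data-to-solution map is continuous into $L^p_{\rm loc}(\R;L^2_+)$ for all $p<\infty$. Off a closed set of times of measure zero, the solution is strongly continuous and conserves mass. At each exceptional time, finitely many distinct points each absorb mass exactly $2\pi$. There are no exceptional times when the mass is at most $2\pi$.

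We also find exactly where the symplectic form of Killip, Marsden, and Vi\c{s}an degenerates. This extends their Hamiltonian formulation to an open dense subset of $L^2_+$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The focusing continuum Calogero--Moser model is the equation
\begin{equation}\label{CCM}\tag{CCM}
iu_t=-u_{xx}+2iu\,\dd_xC_+(|u|^2),\qquad u(0)=q,
\end{equation}
where $x$ lies in $\R$ or $\T=\R/2\pi\mathbb Z$ and $C_+$ is the projection onto the Hardy space $L^2_+$. This space is scaling-critical. The \emph{mass} and the Lax operator are
\[
M(q)=\int|q|^2\,dx\qquad\text{and}\qquad L_q=-i\dd_x-qC_+\bar q .
\]

Global well-posedness in $L^2_+$ for $M(q)<2\pi$ was proved by Badreddine \cite{Ba} on $\T$ and by Killip, Laurens, and Vi\c{s}an \cite{KLV} on $\R$. Both used explicit formulae of the kind discovered by G\'erard \cite{Ge}. Killip, Marsden, and Vi\c{s}an \cite{KMV} then realized the model as a Hamiltonian system on this ball and reproved well-posedness by commuting flows. Their torus equation carries an extra drift. Its solutions are $u(t,x-M(q)t/\pi)$, so our results apply to it as well. The defocusing theory in \cite{KMV} has no mass restriction, and we will not discuss it.

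At the threshold $M(q)=2\pi$, G\'erard and Lenzmann \cite{GL} proved global existence in $H^1_+(\R)$. Chen and Lenzmann \cite{CL} have announced the same in $H^s_+(\T)$ for $s>3/2$. Smooth solutions with mass arbitrarily close to $2\pi$ can blow up in finite time; see \cite{KKK} for $\R$ and \cite{CL} for $\T$.

Mass is known to concentrate in multiples of $2\pi$ at blowup in two settings: for $H^1(\R)$ solutions \cite{KK}, and for finite-gap data on $\T$ \cite{CL}. In the latter case the concentration points are distinct and the poles of the solution continue analytically past the blowup time. Tian and Zhang \cite{TZ} obtain quantization for $L^2_+(\R)$ data under additional structural hypotheses. Their paper also contains a large-mass local theory, so we claim no priority for local well-posedness on the line.

Our main theorem applies to all data in $L^2_+$ and to all times, including those after blowup.

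\begin{theorem}[Well-posedness at every mass]\label{T:main}
In both geometries, there is a map $\Phi:\R\times L^2_+\to L^2_+$, continuous from the norm topology to the weak topology, such that $u(t)=\Phi(t,q)$ satisfies $u(0)=q$ and the following.

\noindent{\rm(i)} For each $(t,q)$ there are an integer $N=N(t,q)\geq0$ and distinct points $a_1,\dots,a_N$ so that
\[
M(u(t))=M(q)-2\pi N
\]
and so that the measure $|u(t)|^2\,dx+2\pi\sum_j\delta_{a_j}$, tested against bounded continuous functions, is continuous in $(t,q)$. We call $t$ \emph{regular} if $N=0$ and \emph{singular} otherwise.

\noindent{\rm(ii)} The set $\{N=0\}$ is an open neighborhood of $\{0\}\times L^2_+$ on which $\Phi$ is norm continuous. If $t$ is regular, then $L_{u(t)}$ is unitarily equivalent to $L_q$ and $\Phi(t+t',q)=\Phi(t',u(t))$ for all $t'\in\R$. If $q\in H^k_+$ for an integer $k\geq2$, then $u$ is $H^k$-continuous on the set of regular times, and it is the maximal classical solution on the component of that set containing $0$.

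\noindent{\rm(iii)} For every $q\in L^2_+$, the singular times form a closed set of Lebesgue measure zero. The function $u$ solves \eqref{CCM} in $H^{-5}$ on all of $\R$, and $q\mapsto u$ is continuous from $L^2_+$ to $L^p_{\rm loc}(\R;L^2_+)$ for every $1\leq p<\infty$.

\noindent{\rm(iv)} If $M(q)\leq2\pi$, then every time is regular. Thus \eqref{CCM} is globally well-posed in $C_tL^2_+$ on the closed ball $\{M\leq2\pi\}$.
\end{theorem}

The blowup solutions mentioned above show that the ball in (iv) cannot be enlarged. Their time translates show that $p=\infty$ is impossible in (iii).

The continuation past blowup is canonical. For $g$ with bounded Fourier support, we will see that $t\mapsto\lan u(t),g\ran$ extends continuously to $\Im t\geq0$ and holomorphically to $\Im t>0$. By the reflection principle and the density of smooth data, $\Phi$ is the only weakly continuous map with this property that agrees with classical solutions for short times. We do not prove uniqueness among all distributional solutions. Nor do we decide whether the singular times are always isolated, or whether data without singular times are dense.

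We turn to the Hamiltonian structure. The form introduced in \cite{KMV} is
\begin{equation}\label{omega}
\omega_q(f,g)=\Re\lan f,\Omega(q)g\ran,\qquad \Omega(q)g=ig+2C_+\bigl[q\,\tilde\dd^{-1}\Re(\bar qg)\bigr].
\end{equation}
Here $\tilde\dd^{-1}$ is convolution with $\frac12\operatorname{sgn}$ on $\R$. On $\T$, it is the Fourier multiplier $1/(i\xi)$, set to zero at $\xi=0$. Theorems 1.1 and 1.2 of \cite{KMV} state that $\omega$ is strongly symplectic on $\{M<2\pi\}$ and degenerates somewhere in each larger ball. We identify all points of degeneracy.

\begin{theorem}[Hamiltonian formulation at every mass]\label{T:symp}
Let $\lambda_*=0$ on $\R$ and $\lambda_*=-1$ on $\T$. Then $\omega_q$ is degenerate if and only if $\lambda_*$ is an eigenvalue of $L_q$. The remaining $q$ form an open dense set $\mathcal U\subset L^2_+$ on which $\omega$ is a strong symplectic form. If $q\in\mathcal U$, then $u(t)\in\mathcal U$ at every regular time. At smooth points of $\mathcal U$, the Hamiltonians of \cite[Theorems 1.1 and 1.2]{KMV} generate the flows stated there.
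\end{theorem}

The proof of Theorem~\ref{T:main} begins by recasting the explicit formulae of \cite{Ba,KLV} as an evolution in the frequency variable. This produces a semigroup of isometries whose unitary part measures the lost mass. That mechanism is the stability principle of G\'erard and Lenzmann \cite{GL2}. The identity \eqref{bubble} below, which gives each bubble mass $2\pi$, was found for finite-gap data in \cite{CL}.

The main new step is (iii), for which we let time be complex. A set of singular times of positive measure would force the same spectral obstruction to occur on an open set of complex times. An energy inequality shows that it occurs only at isolated complex times.

Section~\ref{S:not} fixes notation and Section~\ref{S:Z} constructs $\Phi$. Parts (i), (ii), and (iv) of Theorem~\ref{T:main} are proved in Section~\ref{S:quant} and part (iii) in Section~\ref{S:null}. Section~\ref{S:symp} treats the symplectic form.

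\section{Notations}\label{S:not}

We write $\lan f,g\ran=\int\bar fg$, $\widehat f(\xi)=\frac1{2\pi}\int e^{-i\xi x}f\,dx$, and $D=-i\dd_x$. The functional $\lan f,\cdot\ran$ is denoted by $f^*$.

Let $\Lambda=[0,\infty)$ on the line and $\Lambda=\{0,1,2,\dots\}$ on the torus. Let $dm$ be $\frac1{2\pi}$ times Lebesgue measure or counting measure on $\Lambda$, respectively. For $\eta\in\Lambda$, the operator $S_\eta$ is multiplication by $e^{i\eta x}$ on $L^2_+$. For real $\eta\geq0$, the operator $P_\eta$ is the Fourier projection onto $[0,\eta)$. Thus $S_\eta S_\eta^*=1-P_\eta$ for $\eta\in\Lambda$. We put $\B=\bigcup_\eta\Ran P_\eta$.

We use three known facts.

First, $\|fC_+\bar g(D+1)^{-1}\|_{\rm HS}\lesssim\|f\|_{L^2}\|g\|_{L^2}$ for $f,g\in L^2_+$; see the proof of \cite[Lemma~3.5]{KMV}. Hence, for every $q\in L^2_+$, the operator $L_q$ is selfadjoint on $H^1_+$ with core $\B$. It is bounded below locally uniformly in $q$, and $q\mapsto L_q$ is continuous into the bounded operators $H^1_+\to L^2_+$.

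Second, $u\mapsto u\,\dd_xC_+(|u|^2)$ is Lipschitz from bounded subsets of $L^2_+$ to $H^{-5}$; see the proof of \cite[Proposition~8.1]{KMV}. For $g\in\B$, Fourier inversion gives
\begin{equation}\label{weak}
\bigl\lan g,u\,\dd_xC_+(|u|^2)\bigr\ran=i\int_\Lambda\theta\,\lan g,S_\theta u\ran\lan S_\theta u,u\ran\,dm(\theta).
\end{equation}

Third, solutions of \eqref{CCM} in $C_tH^2_+$, which we call \emph{classical}, are uniquely determined by their initial data \cite{Ba,GL}.

\section{A propagator in the frequency variable}\label{S:Z}

In this section we construct $\Phi$ and derive the operator identities on which the rest of the paper depends. Fix $q\in L^2_+$ and write $L=L_q$. For $\eta\geq0$, set
\begin{equation}\label{Leta}
L^{(\eta)}=D-q(C_+-P_\eta)\bar q=L+\int_{[0,\eta)}(S_\theta q)(S_\theta q)^*\,dm(\theta).
\end{equation}
The first expression shows that
\begin{equation}\label{shift}
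L^{(\eta+\zeta)}S_\eta=S_\eta(L^{(\zeta)}+\eta)\quad\text{and}\quad L^{(\eta+\zeta)}P_\eta=DP_\eta\qquad(\eta\in\Lambda,\ \zeta\geq0).
\end{equation}

For $\Im t\geq0$ and $0\leq\zeta\leq\eta$, let $Z(\zeta,\eta)$ be the propagator determined by
\begin{equation}\label{Z}
\dd_\eta Z(\zeta,\eta)=2it\,Z(\zeta,\eta)\,(L^{(\eta)}-\eta),\qquad Z(\zeta,\zeta)=1,
\end{equation}
and put $Z(\eta)=Z(0,\eta)$.

The perturbation $L^{(\eta)}-L$ is bounded, so $Z$ is given by a Dyson series built on $e^{2it\eta L}$. Consequently $Z$ and $Z^*$ are strongly continuous in $(\zeta,\eta,t,q)$. Moreover, $Z$ is holomorphic in $\Im t>0$ and unitary for real $t$. The perturbation is $C^1$ in $\eta$ on the line and piecewise constant on the torus. Hence $Z$ and $Z^*$ preserve $H^1_+$ and satisfy their differential equations (piecewise) classically there; see \cite{Ph}.

We define
\[
\Sigma_\eta=\Sigma_\eta(t):=Z(\eta)S_\eta\qquad(\eta\in\Lambda).
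\]
On the torus, $\Sigma_1=S_1e^{it(2L+1)}$, whose adjoint appears in the formula of \cite{Ba}.

\begin{lemma}\label{L:alg}
Let $\Im t\geq0$ and $\eta\in\Lambda$.

\noindent{\rm(a)} The operators $\Sigma_\eta$ form a semigroup and $\|\Sigma_\eta\|\leq e^{c\eta\Im t}$, where $c$ depends only on $q$.

\noindent{\rm(b)} Setting $Wg=Z(\eta)e^{it(D-\eta)^2}g$ for $g\in\Ran P_\eta$ defines an operator $W=W(t)$ on $\B$, and $\Sigma_\eta W=WS_\eta$.

\noindent{\rm(c)} On $H^1_+$, we have
\begin{align}
L\Sigma_\eta&=\Sigma_\eta(L+\eta)-T_\eta,& T_\eta&:=\int_{[0,\eta)}\Sigma_\theta\,qq^*\,\Sigma_{\eta-\theta}\,dm(\theta),\label{comm}\\
\dd_t\Sigma_\eta&=i\Sigma_\eta(2\eta L+\eta^2)-2iV_\eta,& V_\eta&:=\int_{[0,\eta)}\theta\,\Sigma_\theta\,qq^*\,\Sigma_{\eta-\theta}\,dm(\theta).\label{dt}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{shift} and uniqueness for \eqref{Z},
\begin{equation}\label{ZS}
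Z(\eta,\eta+\zeta)S_\eta=S_\eta Z(\zeta),\qquad Z(\eta,\eta+\zeta)P_\eta=e^{it[(D-\eta)^2-(D-\eta-\zeta)^2]}P_\eta.
\end{equation}
The first identity gives the semigroup law. The bound in (a) holds for $\eta\leq1$ because $L^{(\zeta)}\geq L$, and then for all $\eta$ by the semigroup law. The second identity shows that $Wg$ does not depend on $\eta$. The first then gives $\Sigma_\eta W=WS_\eta$.

For $g,h\in H^1_+$, differentiate $\theta\mapsto\lan Z(\theta)^*h,L^{(\theta)}Z(\theta,\eta)g\ran$. The contributions of the two propagators cancel, leaving only the increment of \eqref{Leta}. Therefore, for all real $0\leq\zeta\leq\eta$,
\begin{equation}\label{master}
Z(\eta)L^{(\eta)}-Z(\zeta)L^{(\zeta)}Z(\zeta,\eta)=\int_{[\zeta,\eta)}(\Sigma_\theta q)(S_\theta q)^*Z(\theta,\eta)\,dm(\theta).
\end{equation}
Duhamel's formula gives $\dd_tZ(\eta)=2i\int_0^\eta Z(\zeta)(L^{(\zeta)}-\zeta)Z(\zeta,\eta)\,d\zeta$ on $H^1_+$. Inserting \eqref{master}, we get
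\begin{equation}\label{dtZ}
\dd_tZ(\eta)=iZ(\eta)(2\eta L^{(\eta)}-\eta^2)-2i\int_{[0,\eta)}\theta\,(\Sigma_\theta q)(S_\theta q)^*Z(\theta,\eta)\,dm(\theta).
\end{equation}
Now multiply \eqref{master} (with $\zeta=0$) and \eqref{dtZ} on the right by $S_\eta$. Since $Z(\theta,\eta)S_\eta=S_\theta\Sigma_{\eta-\theta}$ for $\theta\in\Lambda$, this yields (c).
\end{proof}

Put $E_\eta(\tau)=e^{i\tau(2\eta L+\eta^2)}$. Integrating \eqref{dt} along a segment gives
\begin{equation}\label{duh}
\Sigma_\eta(t_0+\tau)=\Sigma_\eta(t_0)E_\eta(\tau)-2i\tau\int_0^1V_\eta(t_0+r\tau)\,E_\eta((1-r)\tau)\,dr
\end{equation}
for $t_0\in\R$ and $\Im\tau\geq0$.

The obstruction to regularity is the space
\[
K_t:=(W(t)\B)^\perp .
\]
By Lemma~\ref{L:alg}(b), it is invariant under every $\Sigma_\eta^*$, and
\begin{equation}\label{K}
f\in K_t\iff Z(\eta)^*f=S_\eta\Sigma_\eta^*f\quad\text{for all }\eta\in\Lambda.
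\end{equation}
Note that $K_0=\{0\}$.

For the rest of this section, $t$ is real. Then $W$ extends to an isometry of $L^2_+$ that is strongly continuous in $(t,q)$, and $WP_\eta W^*=1-\Sigma_\eta\Sigma_\eta^*$. Hence
\[
K_t=\bigcap_{\eta\in\Lambda}\Ran\Sigma_\eta .
\]
This space reduces the semigroup. On $K_t$ the operators $\Sigma_\eta$ are unitary. On $K_t^\perp=\Ran W$ they are unitarily equivalent to $S_\eta$, so $\Sigma_\eta^*\to0$ strongly there as $\eta\to\infty$. We define
\begin{equation}\label{Phi}
\Phi(t,q)=u(t):=W(t)^*q .
\end{equation}
This map is weakly continuous and $u(0)=q$. For $g\in\B$, the function $\lan u(t),g\ran=\lan q,W(t)g\ran$ has the holomorphic extension claimed in the introduction.

\begin{proposition}\label{P:flow}
For $g\in\B$, the function $t\mapsto\lan g,u(t)\ran$ is $C^1$ on $\R$. At any time with $K_t=\{0\}$, we have
\begin{gather}
\tfrac d{dt}\lan g,u\ran=\bigl\lan g,\,iu_{xx}+2u\,\dd_xC_+(|u|^2)\bigr\ran,\label{eqn}\\
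L_{u(t)}=W^*LW,\qquad\text{and}\qquad\Phi(t+t',q)=\Phi(t',u(t))\quad\text{for all }t'\in\R.\notag
\end{gather}
\end{proposition}

\begin{proof}
For real $t$, we have $W^*\Sigma_\theta q=S_\theta u$ and $(S_\theta q)^*Z(\theta,\eta)=(\Sigma_\theta q)^*Z(\eta)$. So \eqref{shift} and \eqref{dtZ} give
\[
\dd_tWg=iWD^2g-2i\int_\Lambda\theta\,\lan S_\theta u,g\ran\,\Sigma_\theta q\,dm(\theta),
\]
which is continuous in $t$.

Suppose now that $K_t=\{0\}$, so that $W$ is unitary. Then $\lan\Sigma_\theta q,q\ran=\lan S_\theta u,u\ran$. Pairing the last display with $q$ and using \eqref{weak} yields \eqref{eqn}.

Conjugating \eqref{master} with $\zeta=0$, we find
\begin{equation}\label{conj}
W^*Z(\eta)L^{(\eta)}Z(\eta)^*W=W^*LW+uP_\eta\bar u .
\end{equation}
On $\Ran P_\eta$, the left side equals $D$ and $uP_\eta\bar u=uC_+\bar u$. Thus $W^*LW=L_u$ on the core $\B$, and so the two selfadjoint operators coincide. In particular, the right side of \eqref{conj} is $L_u^{(\eta)}$.

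Let $\tilde Z$ and $\tilde W$ be built from the datum $u(t)$ and the time $t'$. By \eqref{conj}, the operator $W\tilde Z(\eta)W^*Z(\eta)$ solves \eqref{Z} with $t$ replaced by $t+t'$. As $W^*Z(\eta)=e^{-it(D-\eta)^2}$ on $\Ran P_\eta$, it follows that $W(t+t')=W\tilde W$. This proves the last claim.
\end{proof}

\section{Quantization of the lost mass}\label{S:quant}

Here we determine the structure of $K_t$ for real $t$. We write $R_\ka=(L+\ka)^{-1}$ for large $\ka$, so that \eqref{comm} becomes
\begin{equation}\label{res}
R_\ka\Sigma_\eta=\Sigma_\eta R_{\ka+\eta}+R_\ka T_\eta R_{\ka+\eta}.
\end{equation}

\begin{proposition}\label{P:quant}
For real $t$, the space $K_t$ has finite dimension $N$. It has an orthonormal basis $f_1,\dots,f_N$ with
\begin{equation}\label{bubble}
\Sigma_\eta f_j=e^{ia_j\eta}f_j\qquad\text{and}\qquad|\lan q,f_j\ran|^2=2\pi,
\end{equation}
where the $a_j$ are distinct points of $\R$ or $\T$, respectively.
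\end{proposition}

\begin{proof}
Let $Q$ be the orthogonal projection onto a finite-dimensional subspace of $K_t$. Then $\Sigma_\eta\Sigma_\eta^*Q=Q$. The trace norm of $T_\eta$ is at most $\eta M(q)/2\pi$, so \eqref{res} gives
\[
\Tr(R_\ka Q)=\Tr(R_\ka\Sigma_\eta\Sigma_\eta^*Q)\leq\|R_{\ka+\eta}\|\Bigl(\rank Q+\|R_\ka\|\,\frac{\eta M(q)}{2\pi}\Bigr).
\]
Send $\eta\to\infty$, multiply by $\ka$, and send $\ka\to\infty$. The result is $\rank Q\leq M(q)/2\pi$. Thus $K_t$ is finite dimensional, and the commuting unitaries $\Sigma_\eta|_{K_t}$ can be diagonalized simultaneously.

Let $f,g\in K_t$ be joint eigenvectors with the same parameter $a$. Taking a matrix element of \eqref{res} with $\eta=1$, we get
\[
e^{ia}\lan R_\ka g,R_{\ka+1}f\ran=\lan R_\ka g,T_1R_{\ka+1}f\ran .
\]
Multiplying by $\ka^2$ and sending $\ka\to\infty$ gives
\[
\lan g,f\ran=e^{-ia}\lan g,T_1f\ran=\tfrac1{2\pi}\lan g,q\ran\lan q,f\ran.
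\]
So each joint eigenspace is one dimensional and \eqref{bubble} holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(i)]
Split $q$ along $K_t^\perp\oplus K_t$. By \eqref{bubble},
\[
\lan q,\Sigma_\eta q\ran=\int e^{i\eta x}|u(t)|^2\,dx+2\pi\sum_{j=1}^Ne^{ia_j\eta}\qquad(\eta\in\Lambda).
\]
The case $\eta=0$ is the mass identity. The left side is continuous in $(t,q)$, so L\'evy's continuity theorem gives the remaining claim.
\end{proof}

In particular, a time $t$ is regular exactly when $K_t=\{0\}$.

\begin{proof}[Proof of Theorem~\ref{T:main}(ii)]
Weak continuity of $\Phi$ makes $M(u(t))$ lower semicontinuous in $(t,q)$. So the integer $N$ is upper semicontinuous and $\{N=0\}$ is open. On this set, weak continuity and conservation of mass give norm continuity. The unitary equivalence and the flow property are in Proposition~\ref{P:flow}.

Let $q\in H^k_+$. Then $q$ lies in the domain of $L^k$. On the set of regular times, $W$ is unitary and so $W^*$ is strongly continuous. Thus
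\[
(L_{u(t)}+\ka)^ju(t)=W(t)^*(L+\ka)^jq
\]
is $L^2$-continuous there for each $j\leq k$.

The operator $(L_u+\ka)^{-1}:L^2_+\to H^1_+$ depends continuously on $u\in L^2_+$, and $H^j$ is an algebra for $j\geq1$. Hence $(L_u+\ka)^{-j-1}:L^2_+\to H^{j+1}_+$ depends continuously on $u\in H^j_+$. By induction on $j$, we find that $u$ is $H^k$-continuous on the set of regular times.

By \eqref{eqn} and uniqueness, $u$ is the classical solution on the component containing $0$. That solution cannot be extended to a finite endpoint of the component, because its weak limit there has smaller mass.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(iv)]
Suppose that $M(q)\leq2\pi$ and $t$ is singular. By \eqref{bubble}, we have $K_t=\C q$ and $\Sigma_\eta q=e^{ia\eta}q$ for some $a$. Then $T_\eta$ is a multiple of $qq^*$. Applying \eqref{res} to $q$, we see that the nonzero vector $\Sigma_\eta R_{\ka+\eta}q$ is a multiple of $R_\ka q$. Hence $R_\ka q\in\bigcap_\eta\Ran\Sigma_\eta=\C q$. That is, $q\in H^1_+$ and $Lq=\lambda q$ for some $\lambda$.

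On the other hand, \eqref{K} gives $Z(\eta)^*q=e^{i\eta(x-a)}q$ for $\eta\in\Lambda$. On the line, differentiating at $\eta=0$ yields $(x-a+2t\lambda)q=0$. On the torus, $q$ is an eigenvector of $L^{(1)}=L+\frac1{2\pi}qq^*$, and so of $Z(1)^*=e^{-it(2L^{(1)}-1)}$. Thus $e^{ix}q\in\C q$. In both cases $q=0$, which is a contradiction. Well-posedness now follows from (ii).
\end{proof}

\section{Singular times have measure zero}\label{S:null}

We now allow $t$ in $\C_+=\{\Im t>0\}$ and study the set
\[
\Zc=\bigl\{t\in\C_+:\ K_t\text{ contains an eigenvector of $\Sigma_1(t)^*$ with nonzero eigenvalue}\bigr\}.
\]
We first show that $\Zc$ is discrete. We then show that a set of singular times of positive measure would give it interior points.

\begin{lemma}\label{L:riesz}
For $t\in\C_+$, the operator $\Sigma_1^*$ maps $L^2_+$ into $H^1_+$. The nonzero spectrum of $\Sigma_1$ consists of isolated eigenvalues of finite algebraic multiplicity.
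\end{lemma}

\begin{proof}
By holomorphy, $\dd_t\Sigma_1$ is bounded. So \eqref{dt} shows that $\Sigma_1L$ is bounded, which gives the first claim. By \eqref{duh} with $t_0=0$, the operator $\Sigma_1^n-S_nE_n(t)$ is compact. Since $\|E_n(t)\|^{1/n}\to0$, the essential spectral radius of $\Sigma_1$ is zero.
\end{proof}

The next lemma uses the Dirichlet quotient familiar from backward uniqueness for parabolic equations.

\begin{lemma}\label{L:energy}
If $t\in\Zc$, then there are a unit vector $f\in K_t$ and $z\in\C$ so that $\Sigma_\eta^*f=e^{z\eta}f$ for all $\eta\in\Lambda$ and $|\lan q,f\ran|^2\geq2\pi$.
\end{lemma}

\begin{proof}
The relevant eigenspace of $\Sigma_1^*$ meets $K_t$ in a nonzero finite-dimensional space that is invariant under all $\Sigma_\eta^*$. This space contains a joint eigenvector $f$ of the stated form. By Lemma~\ref{L:riesz}, $f\in H^1_+$.

For $0\leq\eta\leq1$, put $A=L^{(\eta)}-\eta$ and $g=Z(\eta)^*f$. Then $\dd_\eta g=-2i\bar tAg$. By \eqref{K}, we have $g=e^{z\eta}S_\eta f$ for $\eta\in\Lambda$. In particular $g(1)\neq0$, so $g$ does not vanish on $[0,1]$. Let $h=g/\|g\|$ and $\varrho=\lan h,Ah\ran$. Using \eqref{Leta}, we compute
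\[
d\varrho=-4\Im t\,\bigl(\|Ah\|^2-\varrho^2\bigr)\,d\eta-d\eta+|\lan S_\eta q,h\ran|^2\,dm(\eta)\leq-d\eta+|\lan q,f\ran|^2\,dm(\eta).
\]
But $\varrho(1)=\lan f,Lf\ran=\varrho(0)$ by \eqref{shift}. Integrating over $[0,1)$ gives $|\lan q,f\ran|^2\geq2\pi$.
\end{proof}

\begin{proposition}\label{P:discrete}
The set $\Zc$ has no accumulation point in $\C_+$.
\end{proposition}

\begin{proof}
Let $t_k\in\Zc$ be distinct and converge to $t_*\in\C_+\cup\{0\}$. Take $f_k$ and $z_k$ from Lemma~\ref{L:energy}. Along a subsequence, $f_k\rightharpoonup f$ and $e^{z_k}\to w$. Then $|\lan q,f\ran|^2\geq2\pi$, so $f\neq0$. Strong continuity gives $f\in K_{t_*}$ and $\Sigma_1(t_*)^*f=wf$. As $K_0=\{0\}$, we must have $t_*\neq0$. So $\Zc$ avoids a neighborhood of the origin.

We claim that $w\neq0$. Otherwise $\Sigma_\eta(t_*)^*f=0$ for every positive $\eta\in\Lambda$. On the line, sending $\eta\to0$ gives $f=0$. On the torus, \eqref{K} gives $e^{-i\bar t_*(2L^{(1)}-1)}f=0$, and again $f=0$.

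For $t$ near $t_*$, let $\Pi_w(t)$ be the Riesz projection of $\Sigma_1(t)^*$ for a small disk about $w$. Its range has a basis $\Pi_w(t)x_1,\dots,\Pi_w(t)x_d$ with fixed vectors $x_j$. This range meets $K_t$ nontrivially if and only if
\[
\det\bigl[\lan W(t)g_i,\Pi_w(t)x_j\ran\bigr]_{i,j=1}^d=0\qquad\text{for all }g_1,\dots,g_d\in\B.
\]
These determinants are antiholomorphic in a fixed disk about $t_*$ and vanish at $t_k$ for large $k$. So they vanish on the whole disk. As $K_t\cap\Ran\Pi_w(t)$ is invariant under $\Sigma_1(t)^*$, the disk lies in $\Zc$.

The set of accumulation points of $\Zc$ in $\C_+$ is therefore both open and closed. It avoids a neighborhood of the origin, so it is empty.
\end{proof}

For real $t$, the eigenvalues in \eqref{bubble} are embedded in the essential spectrum. We next show that, at nearby complex times, they give rise to eigenvalues separated from the rest of the spectrum. No regularity is needed because we work at the parabolic scale $\eta\sim(\Im t)^{-1/2}$.

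Let $\mathcal O$ be the set of $t\in\C_+$ for which the circle $|w|=\exp(-\frac12\sqrt{\Im t})$ misses the spectrum of $\Sigma_1(t)$. For $t\in\mathcal O$, let $\Pi(t)$ be the Riesz projection for the spectrum outside this circle. Then $\mathcal O$ is open, and $\Pi$ is holomorphic and of finite rank.

\begin{proposition}\label{P:gap}
Let $t_0\in\R$ and let $Q$ be the orthogonal projection onto $K_{t_0}$. As $t\to t_0$ in the cone $|\Re t-t_0|<\Im t$, eventually $t\in\mathcal O$, and $\|\Pi(t)-Q\|\to0$.
\end{proposition}

\begin{proof}
Write $t=t_0+\tau$, $s=\Im\tau$, and $n=\lfloor s^{-1/2}\rfloor$, so that $|\tau|n^2\leq\sqrt2$. A superscript $r$ denotes evaluation at the time $t_0+r\tau$. All error terms below are in operator norm and are uniform for $0\leq r\leq1$ and $\eta\in\Lambda\cap[0,n]$.

Since $|\tau|n\to0$ and $Q$ has finite rank,
\begin{equation}\label{basic}
\|\Sigma^r_\eta\|\leq1+o(1),\quad\|E_\eta(r\tau)\|\leq e^{-rs\eta^2}+o(1),\quad QE_\eta(r\tau)=e^{ir\tau\eta^2}Q+o(1).
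\end{equation}
Put $q_\perp=(1-Q)q$ and
\[
\delta(r)=\sup_{\eta\leq n}\|Q\Sigma^r_\eta-Q\Sigma^0_\eta\|.
\]

For fixed $\eta_0\in\Lambda$ and $\eta\geq\eta_0$, the semigroup law and strong continuity give
\[
\|(\Sigma_\eta^r)^*q_\perp\|\leq\|(\Sigma^0_{\eta_0})^*q_\perp\|+o(1).
\]
The first term on the right tends to zero as $\eta_0\to\infty$. Hence $\int_{[0,n]}\|(\Sigma^r_\theta)^*q_\perp\|\,dm(\theta)=o(n)$, and so
\begin{equation}\label{V}
V^r_\eta=\int_{[0,\eta)}\theta\,\Sigma^r_\theta\,qq^*\,\Sigma^0_{\eta-\theta}Q\,dm(\theta)+O\bigl(n^2\delta(r)\bigr)+o(n^2).
\end{equation}

Multiply \eqref{V} on the left by $Q$ and replace $Q\Sigma^r_\theta$ by $Q\Sigma_\theta^0$, at the cost of another $O(n^2\delta(r))$. In the basis \eqref{bubble}, the main term then has entries
\[
\lan f_j,q\ran\lan q,f_k\ran\int_{[0,\eta)}\theta\,e^{ia_j\theta+ia_k(\eta-\theta)}\,dm(\theta)=\tfrac12\eta^2e^{ia_j\eta}\delta_{jk}+O(n),
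\]
because the $a_j$ are distinct. Thus
\[
QV_\eta^r=\tfrac12\eta^2\,\Sigma^0_\eta Q+O\bigl(n^2\delta(r)\bigr)+o(n^2).
\]
Inserting this and \eqref{basic} into \eqref{duh} yields
\[
Q\Sigma^r_\eta=\Bigl[e^{ir\tau\eta^2}-i\tau\eta^2\int_0^re^{i(r-r')\tau\eta^2}\,dr'\Bigr]\Sigma_\eta^0Q+O\Bigl(\int_0^r\delta(r')\,dr'\Bigr)+o(1).
\]
The bracket equals $1$. By Gronwall's inequality, $\delta(r)=o(1)$.

Now \eqref{V} shows that $V^r_n=V^r_nQ+o(n^2)$. By \eqref{duh} and \eqref{basic},
\[
\|\Sigma_n(t)(1-Q)\|\leq\|E_n(\tau)\|+o(1)\leq e^{-1}+o(1).
\]
We also know that $Q\Sigma_n(t)=\Sigma_n(t_0)Q+o(1)$. Since $\Sigma_n(t_0)$ is unitary on $K_{t_0}$ and $\|\Sigma_n(t)\|\leq1+o(1)$, this forces $(1-Q)\Sigma_n(t)Q=o(1)$.

Up to an error $o(1)$, the operator $\Sigma_1(t)^n=\Sigma_n(t)$ is therefore the direct sum of a unitary on $K_{t_0}$ and an operator of norm at most $e^{-1}$. So its spectrum eventually misses the annulus $\frac12\leq|w|\leq\frac34$, and its Riesz projection for the exterior region tends to $Q$. Finally, $\exp(-\frac n2\sqrt s)\to e^{-1/2}\in(\frac12,\frac34)$, so that projection is $\Pi(t)$.
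\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(iii)]
The set $\mathcal S$ of singular times is closed by (ii). Suppose it has positive measure. Following Privalov's classical construction, consider the open cones
\[
\Gamma_k(t_0)=\{t:\ |\Re t-t_0|<\Im t<1/k\}.
\]
Let $\mathcal S_k$ consist of those $t_0\in\mathcal S$ for which $\Gamma_k(t_0)\subset\mathcal O$ and $0<\|\Pi\|\leq2$ on $\Gamma_k(t_0)$. Each $\mathcal S_k$ is closed, and these sets exhaust $\mathcal S$ by Proposition~\ref{P:gap}. So some $\mathcal S_k$ contains a compact set $F$ of positive measure and diameter less than $1/k$. The union $\Gamma=\bigcup_{t_0\in F}\Gamma_k(t_0)$ is a Jordan domain whose boundary is rectifiable and contains $F$.

For $g\in\B$ and $h\in L^2_+$, the function $\lan h,\Pi(t)W(t)g\ran$ is bounded and holomorphic on $\Gamma$. By Proposition~\ref{P:gap}, it tends to zero as $t\to t_0\in F$ within $\Gamma_k(t_0)$, because $W(t_0)g\perp K_{t_0}$. A bounded holomorphic function on such a domain has nontangential limits almost everywhere, and it is identically zero if they vanish on a set of positive length \cite[Chapter~10]{Du}.

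Hence $\Ran\Pi(t)^*\subset K_t$ for every $t\in\Gamma$. This range contains an eigenvector of $\Sigma_1(t)^*$ with nonzero eigenvalue. So $\Gamma\subset\Zc$, contradicting Proposition~\ref{P:discrete}. We conclude that $\mathcal S$ has measure zero.

By Proposition~\ref{P:flow}, the $C^1$ function $\lan g,u(t)\ran$ now satisfies \eqref{eqn} for almost every $t$. Integrating and using the density of $\B$ in $H^5_+$, we obtain
\[
u(t)=q+\int_0^t\bigl[iu_{xx}+2u\,\dd_xC_+(|u|^2)\bigr]\,dt'\qquad\text{in $H^{-5}$, for all }t\in\R.
\]
Finally, let $q_k\to q$ in $L^2_+$. By (ii), $\Phi(t,q_k)\to\Phi(t,q)$ in norm for every $t\notin\mathcal S$. Dominated convergence gives convergence in $L^p_{\rm loc}(\R;L^2_+)$.
\end{proof}

\section{The symplectic form at large mass}\label{S:symp}

We use the following facts from \cite[Section~4]{KMV}, whose proofs impose no restriction on the mass. The form \eqref{omega} is antisymmetric and closed, and $\Omega(q)-i$ is compact. Moreover, by \cite[Lemma~4.2]{KMV}, $\omega_q$ is degenerate if and only if there is a nonzero $G\in L^2$ with strictly positive frequencies so that
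\begin{equation}\label{deg}
G=C_{>0}(\bar qv),\qquad\text{where }v=i\tilde\dd^{-1}(qG).
\end{equation}
Here $C_{>0}$ is the projection onto strictly positive frequencies. On the line it is simply $C_+$.

On the line, $v$ is not obviously square integrable. The next lemma rules out such a zero-energy resonance.

\begin{lemma}\label{L:res}
If $q,G\in L^2_+(\R)$ satisfy \eqref{deg}, then $v\in L^2_+$.
\end{lemma}

\begin{proof}
As $qG$ is integrable with mean zero, $v$ is continuous and vanishes at infinity, and $Dv=qG$. So $\widehat v$ is supported in $[0,\infty)$, and for $\xi>0$,
\[
\widehat v(\xi)=\int_0^1\widehat q\bigl((1-\theta)\xi\bigr)\,\widehat G(\theta\xi)\,d\theta,\qquad\widehat G(\xi)=\int_0^\infty\overline{\widehat q(\zeta)}\,\widehat v(\xi+\zeta)\,d\zeta .
\]
Let $A(\eps)=\|\widehat v\|_{L^2(\eps,\infty)}$. Then $A(\eps)\lesssim\eps^{-1/2}$, because $\xi\widehat v(\xi)$ is bounded. Also, $|\widehat G(\xi)|\leq\|\widehat q\|_{L^2}A(\xi)$.

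Choose $\delta>0$ with $\|\widehat q\|_{L^2}\|\widehat q\|_{L^2(0,\delta)}\leq\frac14$. Minkowski's inequality in $L^2(\eps,\delta)$ gives
\[
A(\eps)\leq A(\delta)+\tfrac14\int_0^1(1-\theta)^{-1/2}A(\theta\eps)\,d\theta\qquad\text{for all }\eps>0.
\]
Thus any bound $A(\eps)\leq a+b\eps^{-1/2}$ improves to $A(\eps)\leq A(\delta)+\frac a2+\frac\pi4b\eps^{-1/2}$. Iterating, we get $A\leq2A(\delta)$.

It follows that $v$ differs from an $L^2_+$ function by a polynomial. That polynomial is zero because $v$ vanishes at infinity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:symp}]
Suppose that \eqref{deg} holds with $G\neq0$. Then $v$ is a nonzero element of $L^2_+$ with strictly positive frequencies; on the line this uses Lemma~\ref{L:res}. Moreover, $Dv=qC_{>0}(\bar qv)$. Testing against the core $\B$, we find that $L_qv=0$ on the line and $L^{(1)}v=0$ on the torus. In the latter case, \eqref{shift} gives $(L_q+1)S_1^*v=0$. So $\lambda_*$ is an eigenvalue of $L_q$.

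Conversely, let $f$ be an eigenfunction with eigenvalue $\lambda_*$. Put $v=f$ on the line and $v=S_1f$ on the torus, and let $G=C_{>0}(\bar qv)$. Then $Dv=qG$, so $G\neq0$ and \eqref{deg} holds.

By the Fredholm alternative, $\mathcal U$ is the set where $\Omega(q)$ is boundedly invertible. Hence $\mathcal U$ is open and $\omega$ is strongly symplectic on it. For real $r$, we have $\Omega(rq)=i+r^2[\Omega(q)-i]$. By compactness, this is invertible for all but countably many $r$, so $\mathcal U$ is dense. Invariance at regular times follows from Theorem~\ref{T:main}(ii).

Lastly, let $H$ and $X$ be the Hamiltonian and the vector field of \cite[Theorem~1.1 or 1.2]{KMV}, and let $q,f\in H^\infty_+$. Both sides of
\[
dH|_{rq}(f)=\omega_{rq}\bigl(f,X(rq)\bigr)
\]
are polynomials in $r\in\R$. They agree for small $r$ by \cite{KMV}, and therefore at $r=1$.
\end{proof}

Although degeneracy and blowup set in at the same mass, they are different phenomena. Indeed, $L_{S_\eta q}=L_q^{(\eta)}$, and by \eqref{shift} this operator is unitarily equivalent to $D|_{\Ran P_\eta}\oplus(L_q+\eta)$. So a sufficiently large Galilean boost moves any datum into $\mathcal U$, including those that blow up.

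\end{document}
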